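\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pp}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\pd}{\operatorname{pd}}

\begin{document}

\title[Healthy vectors in the homotopy Lie algebra]{Healthy vectors in the homotopy Lie algebra \\
(with applications to Vasconcelos' conjecture on K\"ahler differentials and to the growth of conormal modules)}
\author{Claude}
\date{Autonomous unpublished manuscript}

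\begin{abstract}
Let $R=Q/I$, where $I$ is an ideal of finite projective dimension in a Noetherian local ring $Q$. We show that a map from $I/I^2$ to a module with subexponential Betti numbers produces a regular sequence in $I$, modulo which $R$ still has finite projective dimension. This has two consequences.
\begin{itemize}
\item[(i)] A local algebra essentially of finite type over a field of characteristic zero is a complete intersection, unless the Betti numbers of its module of differentials grow exponentially. For reduced algebras the same holds over every perfect field. In particular, Vasconcelos' conjecture on the module of differentials is true.
\item[(ii)] The ideal $I$ is generated by a regular sequence, unless the Betti numbers of $I/I^2$ grow exponentially.
\end{itemize}
The proof carries the healthy vectors and primitive sequences of Frauenfelder and Schlenk from loop spaces to local rings.
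\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(R,\fm,k)$ be a commutative Noetherian local ring and $N$ a finitely generated $R$-module. The \emph{Betti numbers} of $N$ are $\beta_j(N)=\dim_k\Tor^R_j(N,k)$. We call $N$ \emph{subexponential} if
$$
\limsup_{j\to\infty}\,\beta_j(N)^{1/j}\le 1,
$$
and otherwise we say that its Betti numbers \emph{grow exponentially}. Modules of finite projective dimension are subexponential, and so are all finitely generated modules over a complete intersection.

\begin{theorem}\label{t:main}
Let $(Q,\fn,k)$ be a Noetherian local ring, let $I\subset\fn$ be an ideal of finite projective dimension, and put $R=Q/I$. Let $\theta\colon I/I^2\to N$ be a homomorphism to a subexponential $R$-module, and let $c$ be the rank of $\theta\otimes k$. Then $I$ contains a $Q$-regular sequence $g_1,\dots,g_c$ such that $\theta(g_1),\dots,\theta(g_c)$ are linearly independent in $N/\fm N$ and
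$$
\pd_{Q/(g_1,\dots,g_c)}R<\infty .
$$
\end{theorem}

\begin{remarks}
{\bf 1.} There is no restriction on the characteristic, and $Q$ need not contain a field.

{\bf 2.} The case of a free module $N$ goes back to Ferrand \cite{Fe} and Vasconcelos \cite{Va1}. Briggs \cite{Br} proved that $I$ is generated by a regular sequence if $\pd_RN<\infty$ and $\theta\otimes k$ is injective. Theorem~\ref{t:main} allows $N$ to have an infinite resolution, and it allows $\theta\otimes k$ to have a kernel. The second point is what is needed for differentials.
\end{remarks}

\subsection{Applications}
The theorem applies to both ends of the conormal sequence.

\medskip\noindent
{\bf K\"ahler differentials.}
Let $R$ be a local algebra essentially of finite type over a field $K$ of characteristic zero. If $R$ is a reduced complete intersection, then $\pd_R\Omega_{R/K}\le1$. Vasconcelos conjectured that no other algebra has $\pd_R\Omega_{R/K}<\infty$; see \cite{Va2} and the accounts in \cite{AHe,Br}.

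\begin{corollary}\label{c:omega}
Let $S$ be a Noetherian ring, and let $R$ be a local $S$-algebra that is essentially of finite type and of finite flat dimension over $S$. Write $R=Q/I$, where $Q$ is the localization of a polynomial ring $S[y_1,\dots,y_n]$ at a prime. Assume that
\begin{itemize}
\item[(a)] $S$ is a field of characteristic zero, or
\item[(b)] $R_\fp$ is essentially smooth over $S$ for at least one prime $\fp$ of $R$.
\end{itemize}
If $\Omega_{R/S}$ is subexponential, then $I$ is generated by a regular sequence.
\end{corollary}

\begin{corollary}[Vasconcelos' conjecture]\label{c:vasc}
Let $R$ be a local algebra essentially of finite type over a perfect field $K$. If $K$ has positive characteristic, assume that $R$ is reduced. If $\pd_R\Omega_{R/K}<\infty$, then $R$ is a reduced complete intersection.
\end{corollary}

Avramov and Herzog \cite{AHe} proved the conjecture for positively graded algebras in characteristic zero, where the Euler derivation is available. Briggs \cite{Br} deduced it from the Eisenbud--Mazur conjecture on symbolic squares \cite{EM}, which supplies the injectivity of $\theta\otimes k$. We do not use that conjecture. Its analogue in positive characteristic is false \cite{EM}.

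\medskip\noindent
{\bf Conormal modules.}

\begin{corollary}\label{c:conormal}
Let $I$ be a proper ideal of finite projective dimension in a Noetherian local ring $Q$. If $I$ is not generated by a regular sequence, then the Betti numbers of $I/I^2$ over $Q/I$ grow exponentially.
\end{corollary}

Briggs' theorem \cite{Br} says that these Betti numbers are all non-zero. Exponential growth for $I/I^2$ and for $\Omega_{R/K}$ was proved in \cite{AHe} in the graded case of characteristic zero. Avramov \cite[\S8.5]{Av1} asked whether it persists for local rings, and Corollaries~\ref{c:omega} and~\ref{c:conormal} show that it does. To our knowledge these corollaries are new. In the graded case the rate of growth is known to equal that of the residue field. We do not prove this finer statement.

\medskip\noindent
{\bf The method.}
Frauenfelder and Schlenk \cite{FS} bound the growth of loop space homology in two steps. First, a module that is finitely generated but infinite-dimensional contains a \emph{healthy} vector, whose translates form a sequence of independent primitive elements of linearly growing size. Second, products of distinct members of this sequence are independent, and counting them gives growth $e^{\sqrt n}$.

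We follow this plan in the homotopy Lie algebra $L$ of $Q\to R$, which plays the part of the primitive elements in loop space homology. The group ring is replaced by a polynomial ring of cohomology operators. The map $\theta$ defines an ideal $J\subset L$ whose size is at most that of the resolution of $N$. If the theorem fails, a healthy vector gives a primitive sequence in $J$ (Section~\ref{s:healthy}). Products of distinct elements of $J$ cannot satisfy too many relations, and this forces a lower bound of type $e^{\sqrt n}$ on $J$ itself. The estimate can therefore be iterated, and it yields exponential growth (Section~\ref{s:products}).

Several ingredients come from elsewhere. The ideal $J$ is, in substance, Briggs' construction \cite{Br}. Proposition~\ref{p:healthy} is a variant of results of Avramov and Halperin \cite{AHa} and of Briggs, Grifo and Pollitz \cite{BGP}. For $N$ of finite projective dimension, Theorem~\ref{t:main} is within reach of the methods of \cite{Br} and \cite{BGP} combined, although we have not seen this recorded. Lemma~\ref{l:mapping} is the local form of the mapping theorem of F\'elix and Halperin \cite{FH}; see \cite{Av2}. Solvable ideals and ideals of polynomial growth in homotopy Lie algebras were treated in \cite{FHJLT,FHT}. The proof of Proposition~\ref{p:window} is modelled on the ghost lemma arguments of \cite{ABIM}. We prove all that we need from these sources.

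Section~\ref{s:minimal} fixes the setting. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and the corollaries in Section~\ref{s:cor}.

\section{Minimal algebras}\label{s:minimal}

Let $k$ be a field. Graded vector spaces live in non-negative degrees and are finite-dimensional in each degree. We write $Z^\vee$ for the graded dual of $Z$, and a functional has degree $d$ if it vanishes outside $Z_d$. Differentials lower the degree by one. Commutators and tensor products follow the Koszul sign rule.

For a set $X$ of variables of positive degree, $k[X]$ is the exterior algebra on the odd variables tensored with the polynomial algebra on the even ones. We write $\eps\colon k[X]\to k$ for the augmentation and $\fb$ for its kernel.

\begin{definition}
A dg algebra $B=(k[X],\pp)$ is \emph{minimal} if $\pp\fb\subset\fb^2$. For $s\ge1$, it is \emph{$s$-bounded} if $H_j(B)=0$ for all $j>s$.
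\end{definition}

Throughout Sections~\ref{s:minimal} to~\ref{s:products}, $B$ is minimal and $s$-bounded.

\subsection{Primitive elements}
Let $L\subset B^\vee$ be the space of functionals that vanish on $k+\fb^2$. These are the primitive elements of the coalgebra $B^\vee$, and $L$ is dual to the span $kX$ of the variables. For homogeneous $z\in L$ let $\delta_z$ be the derivation of $B$ with $\delta_z(y)=z(y)$ for $y\in X$. Put
$$
[\xi,z]:=\xi\circ\delta_z\circ\pp\in L\qquad(\xi\in L).
$$
This element has degree $\deg\xi+\deg z+1$. Up to signs and a shift of degrees, this is the bracket of the homotopy Lie algebra. A graded subspace $J\subset L$ is an \emph{ideal} if $[L,J]\subset J$.

If $\delta$ is any homogeneous derivation of $B$ with $\eps\delta=z$, then
\begin{equation}\label{e:bracket}
\xi\circ[\pp,\delta]=\pm[\xi,z] .
\end{equation}
Indeed, $\xi\pp=0$, and the restriction of $\xi\delta$ to $\fb^2$ depends only on $\eps\delta$.

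\subsection{Two lemmas}
Put $\fa:=B_{>s}+\pp B_{s+1}$. This is an acyclic dg ideal. It contains $\fb^{s+1}$, and $B/\fa$ is finite-dimensional.

\begin{lemma}\label{l:acyclic}
Let $Y$ be a dg $B$-module that is, as a graded module, of the form $B\otimes W$ for a graded vector space $W$. Then $\fa Y$ is acyclic.
\end{lemma}

\begin{proof}
The subcomplexes $\fa\otimes W_{\le j}$ exhaust $\fa Y$, and their successive quotients are sums of shifts of $\fa$.
\end{proof}

Let $E$ be a strictly graded-commutative dg algebra and $u\in E$ a homogeneous cycle. As usual, $E\langle T\rangle$ with $\pp T=u$ is obtained by adjoining an exterior variable if $\deg u$ is even, and a divided power variable if $\deg u$ is odd \cite[\S6.1]{Av1}. If a variable $x$ of $B$ is a cycle, then adjoining $T$ with $\pp T=x$ gives a quasi-isomorphism $B\langle T\rangle\to B/(x)$. This holds because $B$ is semifree over $k[x]$ and $k[x]\langle T\rangle\simeq k$.

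\begin{lemma}\label{l:mapping}
For every $a\ge1$ there is an extension $E=B\langle T_x\mid x\in X_{<a}\rangle$ with a surjective quasi-isomorphism $E\to B/(X_{<a})$, such that every cycle of positive degree in $E$ lies in $\fb E$.
\end{lemma}

\begin{proof}
Order the variables by non-decreasing degree and treat them one at a time. Suppose that $E\to B/(X')$ has been built for an initial segment $X'$, and let $x$ be the next variable. By minimality, $x$ is a cycle in $B/(X')$. Lift it to a cycle $\tilde x\in E$, which lies in $\fb E$ by induction, and adjoin $T_x$ with $\pp T_x=\tilde x$. The composite
$$
E\langle T_x\rangle\to (B/(X'))\langle T_x\rangle\to B/(X',x)
$$
is a surjective quasi-isomorphism. Modulo $\fb^2E$, the element $\tilde x$ equals $x$ plus multiples of earlier variables. This is because later variables have degree at least $\deg x$, and $\tilde x$ maps to $x$.

Write $E'=E\langle T_x\rangle$, and note that $\pp(\fb E')\subset\fb^2E'$. An element $u\in E'$ of positive degree is congruent modulo $\fb E'$ to an expression $\gamma$ in the variables $T$ alone. Suppose that $\gamma\ne0$, and let $T_y$ be the last variable occurring in $\gamma$. Modulo $\fb^2E'$, the coefficient of $y$ in $\pp u$ is $\pm\pp\gamma/\pp T_y\neq0$. So $u$ is not a cycle.
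\end{proof}

\section{Healthy vectors}\label{s:healthy}

We adapt the vocabulary of \cite{FS}.

\begin{definition}
Let $z\in L_1$. A homogeneous vector $\xi\in L$ is \emph{healthy} for $z$ if all the elements
$$
\xi_0=\xi,\qquad \xi_{n+1}=[\xi_n,z]
$$
are non-zero. A \emph{primitive sequence} is a sequence $(\xi_n)_{n\ge1}$ of linearly independent homogeneous elements of $L$ with $\deg\xi_n=O(n)$.
\end{definition}

If $\xi$ is healthy for $z$, then $\deg\xi_n=\deg\xi+2n$. So $(\xi_n)_{n\ge1}$ is a primitive sequence, and it lies in every ideal that contains $z$.

\begin{proposition}\label{p:healthy}
Let $x_1,\dots,x_c\in X_1$, and let $z_1,\dots,z_c\in L_1$ satisfy $z_i(x_i)=1$ and $z_i(x_l)=0$ for $l\ne i$. If $H(B/(x_1,\dots,x_c))$ is infinite-dimensional, then some $z_i$ has a healthy vector.
\end{proposition}

\begin{proof}
Let $Y=B\langle T_1,\dots,T_c\rangle$ with $\pp T_i=x_i$. It is quasi-isomorphic to $B/(x_1,\dots,x_c)$. Its differential is
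$$
d=\pp+\sum_l x_l\chi_l,
$$
where $\pp$ acts on $B$ and $\chi_l$ lowers the divided power of $T_l$ by one. The $\chi_l$ are commuting chain maps. Hence $M:=H(Y)^\vee$ is a module over the polynomial ring $k[\chi]=k[\chi_1,\dots,\chi_c]$.

This module is finitely generated, as in Gulliksen's theorem \cite{Gu}. Indeed, $Y\to Y/\fa Y$ is a quasi-isomorphism by Lemma~\ref{l:acyclic}, and $(Y/\fa Y)^\vee$ is free of finite rank over the Noetherian ring $k[\chi]$.

Assume that no $z_i$ has a healthy vector. Put $D_i=[\pp,\delta_{z_i}]$, a derivation of $B$ of degree $-2$ with values in $\fb$. By \eqref{e:bracket}, it acts locally nilpotently on $L$. It then acts locally nilpotently on each $L^{\otimes m}$, and hence on the subspace $(\fb^m/\fb^{m+1})^\vee$. Every homogeneous functional vanishes on a power of $\fb$. So $D_i$ acts locally nilpotently on $B^\vee$, and therefore on $Y^\vee$.

Let $\delta_{z_i}$ and $D_i$ act on the factor $B$ of $Y$. Then
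$$
[d,\delta_{z_i}]=D_i+\chi_i .
$$
Thus $\chi_i$ acts on $M$ as $-D_i$, and so locally nilpotently. A finitely generated $k[\chi]$-module on which every $\chi_i$ acts locally nilpotently is finite-dimensional. This contradicts the hypothesis.
\end{proof}

\section{Products of primitive elements}\label{s:products}

For a graded vector space $Z$ and $t>0$ put
$$
|Z|_t:=\sum_{d}\dim Z_d\;e^{-td}.
$$
The aim of this section is the following result.

\begin{theorem}\label{t:gap}
Let $J\subset L$ be an ideal with $|J|_t<\infty$ for all $t>0$. Then $|J|_t=O(\log^2(1/t))$ as $t\to0$. In particular, $J$ contains no primitive sequence.
\end{theorem}

In the next two subsections we fix such an ideal $J$, a number $t\in(0,1]$ and an integer $a\ge1$. We abbreviate $|Z|=|Z|_t$, and we write $J_{[a,2a]}$ for the part of $J$ in degrees $a,\dots,2a$.

Put $B'=B/(X_{<a})=k[X_{\ge a}]$, with augmentation ideal $\fb'$. Choose a homogeneous basis $z_1,\dots,z_v$ of $J_{[a,2a]}$, of degrees $d_1,\dots,d_v$. Choose $x_i\in kX_{d_i}$ with $z_i(x_i)=1$ and $z_l(x_i)=0$ for $l\neq i$. The derivations
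$$
\delta_i:=\delta_{z_i},\qquad D_i:=[\pp,\delta_i]
$$
descend to $B'$. Since $\pp x_l$ is decomposable and has degree less than $2a$, each $x_l$ is a cycle in $B'$. Consequently $D_i(x_l)=0$ in $B'$ for all $i$ and $l$.

\subsection{A small space of functionals}
Let $G\subset(B')^\vee$ be the span of all functionals $\eps\circ\omega$, where $\omega$ is a word in the operators $\delta_i$ and $D_i$ that contains at most $s$ letters $\delta$. The number of letters $D$ is not restricted.

\begin{lemma}\label{l:small}
We have $|G|\le\Gamma$, where $\Gamma:=(2+|J|)^{s(s+1)^s}$.
\end{lemma}

\begin{proof}
Write $D_i=D_i'+D_i''$, where the derivation $D_i'$ sends variables to linear forms and $D_i''$ sends them into $(\fb')^2$.

Let $Z$ be a graded subspace with $J_{\ge a}\subset Z\subset L_{\ge a}$, and let $Z^\perp\subset kX_{\ge a}$ be its annihilator. Let $\Phi_m(Z)$ be the space of functionals on $B'$ that vanish on $(\fb')^{m+1}$ and on the ideal generated by $Z^\perp$. For $m<0$ this space is zero, and for $m\ge0$ we have $|\Phi_m(Z)|\le(1+|Z|)^m$.

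Let $Z^+$ be spanned by $Z$ and by the restrictions to $kX_{\ge a}$ of all $\varphi D_i''$ with $\varphi\in\Phi_s(Z)$. Then $|Z^+|\le|Z|+|Z|(1+|Z|)^s$, and so
\begin{equation}\label{e:plus}
1+|Z^+|\le(1+|Z|)^{s+1}.
\end{equation}
We claim that for $\varphi\in\Phi_m(Z)$ with $m\le s$,
$$
\varphi\delta_i\in\Phi_{m+1}(Z),\qquad
\varphi D_i'\in\Phi_m(Z),\qquad
\varphi D_i''\in\Phi_{m-1}(Z^+).
$$
The statements about powers of $\fb'$ are clear. The derivation $\delta_i$ kills $Z^\perp$ because $z_i\in J$. The derivation $D_i'$ kills $Z^\perp$ by \eqref{e:bracket}, because $J$ is an ideal. Finally, for homogeneous $y\in(Z^+)^\perp$ and $b\in B'$,
$$
\varphi(D_i''(yb))=\varphi(D_i''(y)\,b)\pm\varphi(y\,D_i''b).
$$
The second term vanishes since $y\in Z^\perp$. The first vanishes since the functional $\varphi(\,\cdot\;b)$ lies in $\Phi_s(Z)$. This proves the claim.

Put $Z_0=J_{\ge a}$ and $Z_{r+1}=Z_r^+$. A word in the $\delta_i,D_i',D_i''$ with $p\le s$ letters $\delta$ and $r$ letters $D''$ takes $\eps\in\Phi_0(Z_0)$ into $\Phi_{p-r}(Z_r)$. This is zero unless $r\le s$. Hence $G\subset\Phi_s(Z_s)$, and \eqref{e:plus} gives the bound.
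\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{p:window}
There is a constant $C$, depending only on $s$, such that
$$
|J_{[a,2a]}|\le C\,(1+at)^s\log(2+|J|).
$$
\end{proposition}

\begin{proof}
Define integers $n_0,\dots,n_s\ge1$ recursively. With $m_j=n_0+\dots+n_{j-1}$, let $n_j$ be the least integer such that
\begin{equation}\label{e:nj}
4^{n_j}>\Gamma^2e^{2t(2a+1)m_j}.
\end{equation}
Then $m_{j+1}\le(1+5at)m_j+1+\log_2\Gamma$, and so
$$
m_{s+1}\le(s+1)(1+5at)^s(1+\log_2\Gamma).
$$
Put $p_i=e^{-t(d_i+1)}\le1$. Since $|J_{[a,2a]}|\le e\sum p_i$, it suffices to prove that $\sum p_i<6m_{s+1}$. We assume the contrary.

\medskip\noindent
\emph{Step 1. Counting products.}
Under this assumption there are disjoint sets $\Lambda_0,\dots,\Lambda_s\subset\{1,\dots,v\}$ with $\sum_{i\in\Lambda_j}p_i\ge5n_j$. For a subset $\alpha=\{i_1<\dots<i_n\}$ put $p_\alpha=p_{i_1}\cdots p_{i_n}$ and $D_\alpha=D_{i_1}\cdots D_{i_n}$. Let $\mathcal A_j$ be the set of subsets of $\Lambda_j$ with $n_j$ elements. Choosing the elements of $\alpha$ one at a time, and using $p_i\le1$, we get
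\begin{equation}\label{e:many}
\sum_{\alpha\in\mathcal A_j}p_\alpha\ \ge\ \frac{(4n_j)^{n_j}}{n_j!}\ \ge\ 4^{n_j}.
\end{equation}

Let $\Theta_j$ be the tensor product over $i\in\Lambda_j$ of the spaces $k\oplus kT_i$, where $\deg T_i=d_i+1$. Let $\chi_i$ be the operator on the $i$-th factor with $T_i\mapsto1$ and $1\mapsto0$. The $\chi_i$ commute in the graded sense and have square zero. We define $\chi_\alpha$ and $T_\alpha$ like $D_\alpha$. For $\alpha,\beta\in\mathcal A_j$ we have
\begin{equation}\label{e:pbw}
\chi_\alpha T_\alpha=\pm1,\qquad \chi_\alpha T_\beta=0\quad\text{if }\alpha\ne\beta .
\end{equation}

\medskip\noindent
\emph{Step 2. An inductive construction.}
We construct graded subspaces $W_j\subset\Theta_j$ that are stable under the $\chi_i$. They give complexes
$$
Y_j=B'\otimes W_0\otimes\dots\otimes W_{j-1},\qquad
d=\pp+\sum_{i\in\Lambda_0\cup\dots\cup\Lambda_{j-1}}x_i\chi_i .
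$$
For $0\le j\le s+1$ we also construct a homogeneous cycle $w_j\in Y_j$ of degree at most $(2a+1)m_j$, and a functional $H_j$ on $Y_j$ of the same degree, such that:
\begin{itemize}
\item[(1)] $H_j\circ d=0$ and $H_j(w_j)\ne0$;
\item[(2)] $H_j(x_lY_j)=0$ for all $l\in\Lambda_j\cup\dots\cup\Lambda_s$;
\item[(3)] each \emph{component} $b\mapsto H_j(b\otimes u)$ of $H_j$ is a linear combination of functionals $\eps\circ\omega$, where $\omega$ is a word in the $\delta_i,D_i$ with $j$ letters $\delta$.
\end{itemize}
We start with $Y_0=B'$, $w_0=1$ and $H_0=\eps$. Suppose that stage $j\le s$ has been reached. The operators $\delta_i$ and $D_i$ act on the factor $B'$.

We claim that there is a non-trivial relation
\begin{equation}\label{e:rel}
\sum_{\alpha\in\mathcal A_j}c_\alpha\,H_j\circ D_\alpha=0
\end{equation}
in which all $D_\alpha$ with $c_\alpha\ne0$ have the same degree. Put $\mu=(2a+1)m_j$. The components of $H_j$ span a graded subspace of $G$ in degrees at most $\mu$. A homogeneous basis $\{\varphi\}$ of this subspace has at most $e^{t\mu}|G|$ elements, and every $\varphi D_\alpha$ lies in $G$. If there were no relation, the tuples $(\varphi D_\alpha)_\varphi$ would be linearly independent. Comparing dimensions in each degree would give
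$$
\sum_{\alpha\in\mathcal A_j}p_\alpha\ \le\ \sum_\varphi e^{t\deg\varphi}\,|G|\ \le\ e^{2t\mu}\,\Gamma^2 .
$$
This contradicts \eqref{e:nj} and \eqref{e:many}, and the claim follows.

Now consider the complex $Y_j\otimes\Theta_j$, whose differential $d$ includes the terms $x_i\chi_i$ with $i\in\Lambda_j$. For these $i$, both $\chi_i$ and $D_i$ commute with $d$ in the graded sense, and
$$
[d,\delta_i]=D_i\pm\chi_i .
$$
We replace the letters $D$ in each $D_\alpha$ by letters $\chi$, one at a time. For suitable signs this gives
\begin{equation}\label{e:htpy}
[d,h]=P-\sum_\alpha c_\alpha D_\alpha,\qquad P:=\sum_\alpha\pm c_\alpha\chi_\alpha ,
\end{equation}
where $h$ is a homogeneous linear combination of operators
$$
\chi_{i_1}\cdots\chi_{i_{r-1}}\,\delta_{i_r}\,D_{i_{r+1}}\cdots D_{i_{n_j}}
$$
with all indices in $\Lambda_j$.

Extend $H_j$ to a functional $\widetilde H$ on $Y_j\otimes\Theta_j$ that vanishes on all terms involving a $T_i$ with $i\in\Lambda_j$. By (1) and (2) we have $\widetilde Hd=0$. So \eqref{e:rel} and \eqref{e:htpy} give
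\begin{equation}\label{e:key}
\widetilde H\,h\,d=\pm\widetilde HP .
\end{equation}
By \eqref{e:pbw}, some multiple $\tau$ of some $T_\alpha$ satisfies $P\tau=1$. We define
$$
W_j:=\ker(P\colon\Theta_j\to\Theta_j),\qquad
H_{j+1}:=(\widetilde Hh)|_{Y_{j+1}},\qquad
w_{j+1}:=d(w_j\otimes\tau).
$$
The space $W_j$ is stable under the $\chi_i$. It contains each $\chi_i\tau$, because $P\chi_i\tau=\pm\chi_i1=0$. Hence the cycle
\begin{equation}\label{e:w}
w_{j+1}=\sum_{i\in\Lambda_j}\pm\,x_iw_j\otimes\chi_i\tau
\end{equation}
lies in $Y_{j+1}$. Its degree is at most $(2a+1)m_{j+1}$.

Equation \eqref{e:key} shows that $H_{j+1}d=0$ on $Y_{j+1}$ and that $H_{j+1}(w_{j+1})=\pm H_j(w_j)$. This is (1). Property (2) holds because $h$ commutes, in the graded sense, with every $x_l$ for $l\notin\Lambda_j$. Property (3) follows from the form of $h$.

\medskip\noindent
\emph{Step 3. The contradiction.}
Take $E\to B'$ as in Lemma~\ref{l:mapping}, and lift each $x_i$ to a cycle $\tilde x_i\in\fb E$. Using $E$ and $\tilde x_i$ in place of $B'$ and $x_i$, we obtain dg $B$-modules $\widetilde Y_j$ with chain maps $\widetilde Y_j\to Y_j$. The recursion $\tilde w_0=1$, $\tilde w_{j+1}=d(\tilde w_j\otimes\tau)$ lifts $w_j$ to a cycle $\tilde w_j$. By the analogue of \eqref{e:w}, it lies in $\fb^j\widetilde Y_j$.

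In particular $\tilde w_{s+1}\in\fa\widetilde Y_{s+1}$, so it is a boundary by Lemma~\ref{l:acyclic}. Then $w_{s+1}$ is a boundary in $Y_{s+1}$. This contradicts (1).
\end{proof}

For an ideal containing a primitive sequence, the choice $t=1/a$ in Proposition~\ref{p:window} gives bounds of the form $|J|_{1/a}\ge e^{a/C'}$ for suitable large $a$. This is the growth $e^{\sqrt n}$ of \cite{FS}. Since $J$ occurs on both sides of the estimate, we can go further.

\subsection{Proof of Theorem~\ref{t:gap}}
Put $\psi(t)=2+|J|_t$. The constants $C_1,C_2,C_3$ below depend only on $s$. Let $0<\eta\le t\le1$. Applying Proposition~\ref{p:window} with $a=1,2,4,\dots$, we get
\begin{align*}
\psi(t+\eta)&\le 2+C\log\psi(t)\sum_{i\ge0}e^{-2^i\eta}(1+2^it)^s\\
&\le C_1\,(t/\eta)^s\bigl(1+\log(1/\eta)\bigr)\,\psi(t)^{1/2}.
\end{align*}
Fix $0<\sigma\le1/2$, and put $\ell=\log(1/\sigma)$ and $t_j=\sigma(1+2^{-j})$. Taking $t=t_{j+1}$ and $\eta=t_j-t_{j+1}$ gives
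$$
\psi(t_j)\le C_2\,2^{(s+1)j}\,\ell\;\psi(t_{j+1})^{1/2}.
$$
By induction on $n$,
$$
\log\psi(2\sigma)\le\sum_{j<n}2^{-j}\log\bigl(C_2\,2^{(s+1)j}\ell\bigr)+2^{-n}\log\psi(t_n).
$$
The last term tends to zero because $\psi(t_n)\le\psi(\sigma)<\infty$. Hence $\psi(2\sigma)\le C_3\ell^2$.

A primitive sequence in $J$ would give $|J|_t\ge\sum_{n\ge1}e^{-\kappa nt}$ for some $\kappa>0$. This sum has order $1/t$, so there is no such sequence. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We first say how the objects of the previous sections arise. The algebra $B$ is the closed fibre of a minimal model of $Q\to R$. The ideal $J$ is obtained by lifting $\theta$ to a resolution of $N$.

\subsection{The minimal model}
Choose minimal generators of $I$, and adjoin to $Q$ a set $X_1$ of exterior variables whose differentials are these generators. For $n\ge1$, adjoin a set $X_{n+1}$ of exterior or polynomial variables that kill a minimal generating set of $H_n(Q[X_{\le n}])$. The result is a dg algebra $A=Q[X]$ with a surjective quasi-isomorphism $A\to R$; see \cite[\S7.2]{Av1}.

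No variable occurs with a unit coefficient in the linear part of any $\pp y$. Otherwise $\pp^2y=0$ would contradict the minimality of the chosen generators. So $B=k\otimes_QA$ is minimal. Since $H(B)=\Tor^Q(k,R)$, it is $s$-bounded for $s=\max\{1,\pd_QR\}$. The differential of $A$ identifies $kX_1$ with $I/\fn I$.

\subsection{The ideal defined by $\theta$}

\begin{lemma}\label{l:ideal}
There is an ideal $J\subset L$ with $\dim J_{j+1}\le\beta_j(N)$ for all $j\geq0$, such that $J_1$ consists of the functionals on $I/\fn I$ that factor through $\theta\otimes k$.
\end{lemma}

\begin{proof}
Let $\overline F$ be the minimal free resolution of $N$ over $R$. It lifts to a semifree right dg $A$-module $F$ with $F\otimes_AR=\overline F$. Indeed, a lift of $\overline F_{<j}$ maps onto $\overline F_{<j}$ by a surjective quasi-isomorphism. So the boundaries of the basis elements of $\overline F_j$ lift to cycles, and we adjoin basis elements that kill these cycles.

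Thus $F$ has a basis with $\beta_j(N)$ elements in degree $j$, and $F\to N$ is a surjective quasi-isomorphism. For a basis element $e$ write $\pp e=\sum_{f}f\,a_{fe}$. The coefficients $a_{fe}$ of degree zero lie in $\fn$, because $\overline F$ is minimal.

Next we construct a $Q$-linear derivation $\iota\colon A\to F$ of degree $-1$ with $\pp\iota+\iota\pp=0$. For $x\in X_1$, let $\iota(x)\in F_0$ be a lift of $\theta(\pp x)$. For $x\in X_2$, the element $\iota(\pp x)$ maps to $\theta(\pp\pp x)=0$ in $N$, so it is a boundary. For $x$ of higher degree, $\iota(\pp x)$ is a cycle of positive degree by induction, so it is again a boundary. In both cases we choose $\iota(x)$ with $\pp\iota(x)=-\iota(\pp x)$.

Write $\iota(u)=\sum_ee\,\iota_e(u)$. Each $\iota_e$ is a derivation of $A$ of degree $-\deg e-1$. Comparing coefficients in $\pp\iota+\iota\pp=0$ gives
$$
[\pp,\iota_f]=\pm\sum_ea_{fe}\,\iota_e ,
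$$
where the sum is finite on each element of $A$. Now reduce modulo $\fn$, so that $a_{fe}\in\fb$. Let $J$ be the span of the functionals $z_e:=\eps\iota_e\in L$. For homogeneous $\xi\in L$, equation \eqref{e:bracket} gives
$$
[\xi,z_f]=\pm\sum_e\xi(a_{fe})\,z_e\in J .
$$
So $J$ is an ideal. The other two assertions hold by construction.
\end{proof}

\subsection{The regular sequence}
We shall use the following theorem of Auslander and Buchsbaum \cite[Corollary~1.4.7]{BH}.
\begin{itemize}
\item[(AB)] A non-zero ideal of finite projective dimension in a Noetherian local ring contains a non-zerodivisor.
\end{itemize}

Suppose that $g_1,\dots,g_j\in I$ is a $Q$-regular sequence, possibly empty, and that the $\theta(g_i)$ are linearly independent in $N/\fm N$. Put $Q_j=Q/(g_1,\dots,g_j)$. We claim that
\begin{equation}\label{e:fin}
\pd_{Q_j}R<\infty .
\end{equation}

The $g_i$ are independent in $I/\fn I$. So we can choose the minimal model with variables $x_1,\dots,x_j\in X_1$ such that $\pp x_i=g_i$. The Koszul complex $Q[x_1,\dots,x_j]$ is quasi-isomorphic to $Q_j$, and $A$ is semifree over it. Hence $A\otimes_{Q[x_1,\dots,x_j]}Q_j$ is a free resolution of $R$ over $Q_j$, and
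$$
\Tor^{Q_j}(R,k)=H\bigl(B/(x_1,\dots,x_j)\bigr).
$$
Let $J$ be the ideal of Lemma~\ref{l:ideal}. It contains functionals $z_1,\dots,z_j\in J_1$ dual to $x_1,\dots,x_j$. If \eqref{e:fin} failed, Proposition~\ref{p:healthy} would give a healthy vector for some $z_i$, and hence a primitive sequence in $J$. But $N$ is subexponential, so $|J|_t<\infty$ for all $t>0$. This contradicts Theorem~\ref{t:gap}, and \eqref{e:fin} follows.

If $j=c$, we are done. If $j<c$, the ideal
$$
I_j=\{g\in I\mid\theta(g)\in\fm N+R\,\theta(g_1)+\dots+R\,\theta(g_j)\}
$$
contains $g_1,\dots,g_j$ and is strictly smaller than $I$. So $IQ_j\neq0$. By \eqref{e:fin} and (AB), the ideal $I$ lies in no associated prime of the $Q$-module $Q_j$. Prime avoidance, which allows one ideal that is not prime, gives an element $g_{j+1}\in I$ outside $I_j$ and outside these primes. The sequence $g_1,\dots,g_{j+1}$ again satisfies our assumptions, and induction completes the proof. \qed

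\section{Examples}

\subsection{A class of examples}
Let $R_0=Q_0/I_0$ with $Q_0$ regular local. Put $Q=Q_0[[y_1,\dots,y_c]]$ and $I=I_0Q+(y_1^2,\dots,y_c^2)$. Then $I/I^2$ maps onto the free module $I/(I^2+I_0Q)$ of rank $c$, and $g_i=y_i^2$ is a sequence as in Theorem~\ref{t:main}. So a non-zero $c$ does not by itself make $R$ a complete intersection.

The Betti numbers of the whole conormal module see the ring $R_0$. For instance, let $Q_0=k[[u,v]]$ and $I_0=(u,v)^2$. The module $I_0/I_0^2$ has length $7$ and three generators, so its first syzygy is $k^2$. Its Betti numbers are $3,2,4,8,\dots$, in agreement with Corollary~\ref{c:conormal}.

\subsection{Two counterexamples}
The hypothesis $\pd_QR<\infty$ cannot be omitted. If $Q$ is singular and $I=\fn$, then $I/I^2$ is free over $R=k$, but $I$ is not generated by a regular sequence.

In characteristic $p>0$ some hypothesis like (b) is needed in Corollary~\ref{c:omega}. The algebra $R=K[u,v]/(u^p,v^p)^2$ has a free module of differentials. It is not a complete intersection, since its defining ideal has height two and needs three generators.

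\section{Proof of Corollaries~\ref{c:omega}, \ref{c:vasc} and~\ref{c:conormal}}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:omega}]
We may localize $S$ so that $S\to Q$ is local. Let $k_S$ be the residue field of $S$. The ring $Q$ is flat over $S$, and $\overline Q=k_S\otimes_SQ$ is regular. So
$$
k\otimes^{\mathbf L}_QR\simeq k\otimes^{\mathbf L}_{\overline Q}(k_S\otimes^{\mathbf L}_SR)
$$
has bounded homology, that is, $\pd_QR<\infty$.

In the conormal sequence
$$
I/I^2\longrightarrow R\otimes_Q\Omega_{Q/S}\longrightarrow\Omega_{R/S}\longrightarrow0
$$
the middle term is free. Hence the image $N$ of the first map is subexponential. Apply Theorem~\ref{t:main} to the surjection $\theta\colon I/I^2\to N$, and write $(g)=(g_1,\dots,g_c)$. The $\theta(g_i)$ generate $N$, so
\begin{equation}\label{e:I}
I=(g)+I',\qquad I':=\{f\in I\mid df\in I\,\Omega_{Q/S}\}.
\end{equation}
We show that $I=(g)$. If not, then by (AB) the ideal $I/(g)$ contains a non-zerodivisor of $Q/(g)$.

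In case (b), regard $\fp$ as a prime of $Q$. The conormal sequence is left exact at $\fp$, so $I'_\fp=I_\fp^2$. By \eqref{e:I} and Nakayama's lemma, $I_\fp=(g)_\fp$. This is impossible, since a non-zerodivisor remains non-zero in every localization at a prime.

In case (a) we use a valuation argument, as in \cite{Hu}. Let $\fq$ be a minimal prime of $(g)$. Then $I\not\subset\fq$, so $Q/\fq$ is not a field. Let $O$ be the local ring at a generic point of the exceptional divisor in the normalized blow-up of the maximal ideal of $Q/\fq$. It is a discrete valuation ring that dominates $Q/\fq$ and is essentially of finite type over $S$. Let $u$ be a uniformizer. In characteristic zero, $\Omega_{O/S}$ is free and $du$ is part of a basis. So there is an $S$-derivation $\Delta$ of $O$ with $\Delta u=1$.

We have $IO=u^mO$ for some $m\ge1$. The $g_i$ vanish in $O$, so by \eqref{e:I} some $f\in I'$ has image $wu^m$ with $w$ a unit. By the definition of $I'$, the element $\Delta(wu^m)$ lies in $IO$. But
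$$
\Delta(wu^m)=mwu^{m-1}+u^m\Delta w
$$
has order $m-1$. This contradiction shows that $I=(g)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:vasc}]
A reduced algebra over a perfect field is essentially smooth at its minimal primes. So (a) or (b) holds, and $R$ is a complete intersection by Corollary~\ref{c:omega}.

It remains to see that $R$ is reduced in characteristic zero. Let $\fp$ be an associated prime of $R$. By the Auslander--Buchsbaum formula, $\Omega_{R_\fp/K}$ is free. In characteristic zero this implies that $R_\fp$ is regular \cite[\S7]{Ku}. Having depth zero, $R_\fp$ is a field. Hence $R$ is reduced.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conormal}]
If $I/I^2$ is subexponential, apply Theorem~\ref{t:main} to its identity map. The resulting regular sequence spans $I/\fn I$, so it generates $I$.
\end{proof}

\end{document}
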